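\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\KL}{KL}

\title[Restricted projections for fractal families]{A restricted projection theorem for fractal families of subspaces in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Marstrand's projection theorem for measures on the Grassmannian that avoid Schubert cycles at most scales after a linear, possibly very anisotropic, renormalization. As a consequence, the theorem of Gan, Guo and Wang on tangent spaces of non-degenerate curves in $\R^n$ holds with respect to every uniformly perfect measure on the curve, however small its dimension. For Furstenberg measures of random matrix products, Marstrand's theorem holds for all Borel sets if and only if it holds for linear subspaces.
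\end{abstract}

\maketitle

\section{Introduction}

Fix $1\le m<n$. Write $P_V$ for the orthogonal projection onto a subspace $V\subset\R^n$, and $\dim$ for Hausdorff dimension. We say that a probability measure $\nu$ on the Grassmannian $Gr(m,\R^n)$ has the \emph{Marstrand property} if, for every Borel set $E\subset\R^n$,
\begin{equation}\label{marstrand}
\dim P_V(E)=\min\{\dim E,m\}\quad\text{for $\nu$-a.e. }V.
\end{equation}
The rotation invariant measure has this property, by theorems of Marstrand and Mattila (see \cite{Mat95}). The restricted projection problem asks which singular measures have it. Testing \eqref{marstrand} on linear subspaces gives a necessary condition, namely that Schubert cycles have no mass:
\begin{equation}\label{schubert}
\nu\{V: V^\perp\cap Z\ne\{0\}\}=0\quad\text{for every }Z\in Gr(m,\R^n).
\end{equation}
This is not sufficient. Already for $n=2$ there are measures of dimension arbitrarily close to $1$ without the Marstrand property \cite{KM75}.

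Two lines of work are closest to ours. The first concerns length measure on curves. Call a $C^n$ curve $\gamma:[-1,1]\to\R^n$ \emph{non-degenerate} if $\gamma'(\theta),\dots,\gamma^{(n)}(\theta)$ are independent for each $\theta$. Let $\Pi^{(m)}_\theta$ be the orthogonal projection onto the span of the first $m$ of these vectors. The conjecture of F\"assler and Orponen \cite{FO14} in $\R^3$ was settled in \cite{KOV25,PYZ22,GGG26}. Gan, Guo and Wang \cite{GGW24} then used decoupling to prove \eqref{marstrand} for $\Pi_\theta^{(m)}$, for smooth $\gamma$, all $m,n$ and Lebesgue almost every $\theta$.

The second line concerns fractal measures. A probability measure $\nu$ on $\R$ is \emph{uniformly perfect} if there are $\beta<1<C$ and $r_0>0$ with
\begin{equation}\label{perfect}
\nu(B(\theta,r))\le\beta\,\nu(B(\theta,Cr)),\qquad \theta\in\R,\ 0<r\le r_0.
\end{equation}
All Ahlfors regular measures of positive dimension are examples. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ26}, building on Orponen and Shmerkin \cite{OS26}, proved that uniformly perfect measures of directions in the plane have the Marstrand property. In $\R^n$ they proved it for measures that, in every small ball, keep a fixed proportion of their mass away from each Schubert cycle. When $n\ge3$, a measure on a smooth curve never satisfies this hypothesis. As noted in \cite[Section 1.1]{CSWZ26}, it was unclear how to extend the proofs for curves beyond length measure. Our first theorem gives this extension.

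\begin{theorem}\label{curves}
Let $\gamma:[-1,1]\to\R^n$ be a non-degenerate $C^n$ curve and let $\nu$ be a uniformly perfect measure on $[-1,1]$. For every Borel set $E\subset\R^n$,
\[
\dim\Pi^{(m)}_\theta(E)=\min\{\dim E,m\}\quad\text{for $\nu$-a.e. }\theta.
\]
\end{theorem}

The second theorem is about the families that arise in dynamics. Let $g_1,g_2,\dots$ be independent and identically distributed in a compact subset of $GL_n(\R)$, with Lyapunov exponents $\chi_1\ge\dots\ge\chi_n$. If $\chi_m>\chi_{m+1}$, the Oseledets space
\begin{equation}\label{oseledets}
K=\Big\{x:\limsup_{j\to\infty}\tfrac1j\log|g_j\cdots g_1x|\le\chi_{m+1}\Big\}
\end{equation}
has codimension $m$. The law of $K^\perp$ is the \emph{Furstenberg measure} on $Gr(m,\R^n)$.

\begin{theorem}\label{walks}
Assume $\chi_m>\chi_{m+1}$. The Furstenberg measure has the Marstrand property if and only if it satisfies \eqref{schubert}.
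\end{theorem}

The general tool for such measures has been the theorem of Bourgain \cite{Bou10} and He \cite{He20}, which gives a small gain over $\frac mn\dim E$. Lin \cite{Lin25} raised the question of optimal projection theorems under a Schubert condition. Theorem \ref{walks} also yields the dimension of self-affine measures in every $\R^n$. The cases $n=2$ and $n=3$ are due to B\'ar\'any, Hochman and Rapaport \cite{BHR19} and to Rapaport \cite{Rap24}. The deduction follows the planar one in \cite{CSWZ26}.

\begin{corollary}\label{affine}
Let $\{x\mapsto A_ix+t_i\}$ be a finite system of invertible affine contractions of $\R^n$ with the strong separation condition. Suppose that the $A_i$ act strongly irreducibly and proximally on $\bigwedge^m\R^n$ for each $1\le m<n$. Then every self-affine measure with positive weights has dimension equal to its Lyapunov dimension.
\end{corollary}

Both theorems are cases of one result. For $g\in GL_n(\R)$, let $\sigma_1(g)\ge\dots\ge\sigma_n(g)$ be the singular values and put $\gap(g)=\sigma_m(g)/\sigma_{m+1}(g)$. Let $K(g)$ be the span of the last $n-m$ right singular vectors. For subspaces $K,Z$, let $\angle(K,Z)$ be the sine of the smallest angle between them.

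\begin{definition}\label{renorm}
Let $\om=(\om_0,\om_1,\dots)$ be a random sequence in standard Borel spaces, with law $\PP$, and write $\om^j=(\om_0,\dots,\om_j)$. A \emph{renormalization} is a sequence of matrices $G_j=G_j(\om^j)$, with $G_0=I$, such that for some integer $A\ge1$, some $0<\lambda\le1$ and all $j,k\ge0$:
\begin{enumerate}
\item[(R1)] $G_{j+1}G_j^{-1}$ and its inverse have norm at most $2^A$;
\item[(R2)] $\PP\big(\gap(G_{j+k}G_j^{-1})<2^{\lambda k}\mid\om^j\big)\le A2^{-\lambda k}$.
\end{enumerate}
The limit $K=\lim_jK(G_j)$ then exists almost surely (Lemma \ref{singular}). The renormalization is \emph{non-degenerate} if, in addition:
\begin{enumerate}
\item[(R3)] for every $\eta>0$ there is $\e>0$ such that, for all large $J$, with probability at least $1-2^{-\e J}$, all but $\eta J$ of the indices $j\le J$ satisfy
\begin{equation}\label{nonconc}
\sup_{Z\in Gr(m,\R^n)}\PP\big(\angle(G_jK,Z)\le\e\mid\om^j\big)\le\eta.
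\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
For every non-degenerate renormalization, the law of $K^\perp$ has the Marstrand property.
\end{theorem}

Condition (R3) is modelled on the spread-out measures of \cite{OS26} and the decaying measures of \cite{KLW04}. The new freedom is that $G_j$ may have any shape, whereas \cite{OS26,CSWZ26} rescale balls in the Grassmannian. The theorem does not cover a general smooth curve in $Gr(m,\R^n)$ for $1<m<n-1$. Nor do we obtain positive measure when $\dim E>m$, which Jeon and Oh \cite{JO26} proved for length measure on non-degenerate curves.

The proof uses Shannon entropy, and needs no decoupling or sum-product theorem. Averaging entropy over scales comes from \cite{HS12}, and anisotropic partitions are used in a related way in \cite{BH24}. Lemma \ref{product} is an entropy form of the product structure inside slabs in \cite{OS26}. Where \cite{OS26} use an inverse theorem for convolutions, we use the principle of \cite{KV83} that small entropy growth implies almost invariance. The sum in Section \ref{output} resembles Glimm's interaction functional \cite{Gli65}.

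\medskip
\noindent{\bf Notation.}
\begin{enumerate}
\item Logarithms have base $2$. Implicit constants may depend on $n$ and on the renormalization. We put $\pi_K=P_{K^\perp}$ and $d(K,K')=\|P_K-P_{K'}\|$. The $\delta$-covering number of $E$ is $|E|_\delta$.
\item For $u\in\mathbb Z$, $[z]_u$ is the corner of the dyadic cube of side $2^{-u}$ containing $z$. In a subspace we use a measurably chosen orthonormal basis.
\item $H$, $h$, $I$ and $\KL$ denote entropy, differential entropy, mutual information and relative entropy. For discrete $X$, the random variable $\imath(X\mid W)$ is minus the logarithm of the conditional probability, given $W$, of the value that $X$ takes.
\item $\varphi_M$ is the centered Gaussian density with covariance $M^2I$.
\end{enumerate}

\section{Idea of the proof}

We prove a discretized statement with a power saving. Fix a non-degenerate renormalization until the end of Section \ref{output}.

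\begin{theorem}\label{discrete}
Given $0<s\le m$ and $\eta>0$, there is $\e>0$ such that the following holds for all small dyadic $\delta$. Let $\mu$ be a probability measure on $[0,1)^n$ with $\mu(B(z,r))\le\delta^{-\e}r^s$ for all $z$ and all $r\ge\delta$. Then, with probability at least $1-\delta^\e$, every Borel set $E$ with $\mu(E)\ge\delta^\e$ satisfies
\[
|\pi_K(E)|_\delta\ge\delta^{-s+\eta}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{discrete}]
Let $\mu$ be a probability measure on $[0,1)^n$ with $\mu(B(z,r))\le Cr^s$, where $s\le m$. By Borel--Cantelli, almost surely the conclusion of Theorem \ref{discrete} holds at $\delta=2^{-N}$ for all large $N$. Suppose that $\mu(E)>0$ and $\dim\pi_K(E)<s-2\eta$. Take fine dyadic covers of $\pi_K(E)$ and sort the cubes by size. For infinitely many $N$, this gives a subset of $E$ of measure at least $N^{-2}\mu(E)$ whose projection lies in at most $2^{(s-2\eta)N}$ cubes of side $2^{-N}$. This is a contradiction. Hence, almost surely,
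\begin{equation}\label{measures}
\dim\pi_K(E)\ge s\quad\text{for every Borel set $E$ with }\mu(E)>0.
\end{equation}
Frostman's lemma \cite{Mat95} now gives the lower bound in \eqref{marstrand}. The upper bound is trivial.
\end{proof}

From now on $N\to\infty$ along a sequence. For each $N$, we are given a law $\Q$ for a pair $(x,\om)$, with $x\in[0,1)^n$, such that
\begin{equation}\label{tilt}
\kappa:=\E\,\KL\big(\Q(\om\in\cdot\mid x)\,\|\,\PP\big)=o(N).
\end{equation}
Expectations and entropies refer to $\Q$. We write w.h.p.\ for ``with $\Q$-probability $1-o(1)$''. Put
\[
y=\pi_Kx,\qquad \mathsf a(u)=\imath([x]_u\mid\om),\qquad \mathsf b(u)=\imath([y]_u\mid\om).
\]

\begin{proposition}\label{key}
Assume \eqref{tilt}, and let $t=t(N)$ be an integer in $[0,N]$. Then w.h.p.
\[
\mathsf b(N)\ge\min\{\mathsf a(N)-nt,\ \mathsf b(N-t)+mt\}-o(N).
\]
\end{proposition}

We will use three consequences of Markov's inequality. Each holds outside an event of probability $O(2^{-T})$.
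\begin{enumerate}
\item[(E1)] If $X'$ has at most $B$ possible values given $(X,W)$, then $\imath(X'\mid W)\le\imath(X\mid W)+\log B+T$.
\item[(E2)] $\imath(X\mid W,W')\le\imath(X\mid W)+T$.
\item[(E3)] The conditional law of a random point $z$ gives the ball $B(z,O(2^{-u}))$ at most $2^T$ times the mass of the dyadic cube of side $2^{-u}$ containing $z$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{discrete} from Proposition \ref{key}]
Take counterexamples with $\e\to0$ and $\delta=2^{-N}\to0$. Sample $\om$ from $\PP$ conditioned on failure. Then sample $x$ from $\mu$ conditioned on a set $E_\om$ that witnesses the failure. At the cost of a constant in the covering number, $E_\om$ is a union of dyadic $\delta$-cubes, so it can be chosen measurably. The resulting law $\Q$ has density at most $\delta^{-2\e}$ with respect to $\mu\times\PP$, which gives \eqref{tilt}. Also $\mathsf a(u)\ge su-o(N)$ for $0\le u\le N$, and $\mathsf b(N)\le(s-\eta)N+o(N)$ w.h.p.\ by (E1).

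Fix an integer $B>2n/\eta$ and put $t=\lfloor N/B\rfloor$. Apply Proposition \ref{key} with $t,2t,\dots,Bt$ in place of $N$. Since $s\le m$, induction on $i$ gives $\mathsf b(it)\ge sit-nt-o(N)$ w.h.p. The case $i=B$ is a contradiction.
\end{proof}

It remains to prove Proposition \ref{key}. Replace $x$ by a uniformly random point of its dyadic cube of side $2^{-N}$. This does not increase $\kappa$. By (E1), it changes the quantities in the proposition by $O(\log N)$ w.h.p. Define
\[
K_j=G_jK,\qquad X_{j,u}=[G_jx]_u,\qquad Y_{j,u}=[\pi_{K_j}G_jx]_u.
\]
For fixed $\om$, the variable $Y_{j,u}$ is a function of $y$. Its level sets, which we call cells, are congruent parallelepipeds in $K^\perp$. Let $\mathrm{vol}_{j,u}$ be their volume, and set
\begin{equation}\label{phiD}
\phi(j,u)=\imath(X_{j,u}\mid y,\om),\qquad D(j,u)=-\imath(Y_{j,u}\mid\om)-\log\mathrm{vol}_{j,u}.
\end{equation}
Thus $\phi(j,\cdot)$ grows at the scales where the fiber through $x$ branches. The logarithmic density $D(j,\cdot)$ grows at the scales where the projection is not uniform.

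Proposition \ref{key} can fail only if $\phi(0,\cdot)$ grows at a coarse scale and $D(0,\cdot)$ grows at a finer one. The matrices $G_j$ shrink the fiber relative to the projection, so for large $j$ these scales come in the opposite order. They must therefore cross. At a crossing, we find two well separated points on one fiber. Their difference changes as more of $\om$ is revealed, while the law of each point hardly changes. By (R3), this law is almost invariant under translations in all directions transverse to the fiber. So the projection is uniform there, and no crossing can occur.

\section{Renormalization and entropy inequalities: Typical steps}

Write $g_{j,k}=G_{j+k}G_j^{-1}$ and $K_{j,k}=K(g_{j,k})$. Let $\cE_{j,k}$ be the event that $\gap(g_{j,k'})\ge2^{\lambda k'}$ for all $k'\ge k$.

\begin{lemma}\label{singular}
The limit $K$ exists almost surely. Moreover:
\begin{enumerate}
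\item[(a)] $\PP(\cE_{j,k}^c\mid\om^j)\lesssim2^{-\lambda k}$, and $d(K_j,K_{j,k})\lesssim2^{-\lambda k}$ on $\cE_{j,k}$.
\item[(b)] Given $\eta>0$, if $k$ is large, the $\PP$-probability that $\cE_{j,k}$ fails for more than $\eta J$ indices $j\le J$ decays exponentially in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\dist(z,K(g))\le|gz|/\sigma_m(g)$ for all $z$. Together with (R1), this gives
\[
d(K_{j,k},K_{j,k+1})\lesssim\gap(g_{j,k})^{-1},\qquad d(G_jK_{0,j+k},K_{j,k})\lesssim_j\gap(g_{j,k})^{-1}.
\]
Now (R2) yields the existence of $K$ and (a).

For (b), cover the bad indices greedily from the left by disjoint intervals $[j,j+k')$ with $j\le J$, $k'\ge k$ and $\gap(g_{j,k'})<2^{\lambda k'}$. By (R2), a given collection of intervals occurs with probability at most $\prod A2^{-\lambda k'}$. The sum over collections of total length at least $\eta J$ is at most
\[
2^{-\lambda\eta J/2}\Big(1+\sum_{k'\ge k}A2^{-\lambda k'/2}\Big)^{J+1}.\qedhere
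\]
\end{proof}

Set
\[
J=\lceil4N/\lambda\rceil,\qquad U=4AJ,\qquad p=\lceil N^{1/4}\rceil.
\]
For an event $\cE$ depending on $\om$, data processing gives $\Q(\cE)\log(1/\PP(\cE))\le\kappa+1$. Hence, for fixed $c>0$,
\begin{equation}\label{transfer}
\PP(\cE)\le2^{-cN}\quad\Longrightarrow\quad\Q(\cE)=o(1).
\end{equation}

\begin{lemma}\label{typical}
Let $k=k(N)\to\infty$. Let $i\in[0,2J]$ be a random index, independent of $(x,\om)$, which takes each value with probability $O(1/J)$. Let $R$ be a random variable that determines $i$, and suppose that
\begin{equation}\label{localKL}
\E\,\KL\big(\Q(\om^{i+k}\in\cdot\mid\om^i,R)\,\|\,\PP(\om^{i+k}\in\cdot\mid\om^i)\big)=o(1).
\end{equation}
Then $\cE_{i,k}$ holds w.h.p. Also, for every $\eta>0$ there is $\e>0$ such that, with probability $1-O(\eta)-o(1)$,
\begin{equation}\label{Qnonconc}
\sup_{Z\in Gr(m,\R^n)}\Q\big(\angle(K_{i,k},Z)\le\e\mid\om^i,R\big)\le2\eta.
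\end{equation}
In particular, if $Z$ is determined by $(\om^i,R)$, then $\angle(K_i,Z)\ge2^{-p}$ w.h.p.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{singular}(b) and \eqref{transfer}. By (R3) and \eqref{transfer}, the index $i$ satisfies \eqref{nonconc} with probability $1-O(\eta)-o(1)$. By Lemma \ref{singular}(a), we may replace $K_i$ there by $K_{i,k}$, if we halve $\e$ and add $o(1)$ to $\eta$. Since $K_{i,k}$ depends only on $\om^{i+k}$, Pinsker's inequality and \eqref{localKL} give \eqref{Qnonconc}. The last claim follows by letting $\eta\to0$.
\end{proof}

For $R=i$, the chain rule bounds the left side of \eqref{localKL} by $O(k\kappa/J)$. So the lemma applies in this case if $k\to\infty$ slowly.

Let $Z(g)=g(K(g)^\perp)$. Call a pair of indices $i<j$ \emph{hyperbolic} if $g=G_jG_i^{-1}$ satisfies
\[
\gap(g)\ge2^{\lambda(j-i)}\quad\text{and}\quad\angle(K_j,Z(g))\ge2^{-p}.
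\]
For such a pair and all $z\in\R^n$,
\begin{equation}\label{hyp}
\|g|_{K_i}\|\le2^p\sigma_{m+1}(g),\qquad \dist(gz,K_j)\ge2^{-p}\sigma_m(g)\dist(z,K_i).
\end{equation}
The first bound holds because $\|\pi_{Z(g)}g\|=\sigma_{m+1}(g)$. For the second, add an element of $K_i$ to $z$ so that $gz\in Z(g)$. Then $\dist(gz,K_j)\ge2^{-p}|gz|\ge2^{-p}\sigma_m(g)|z|$.

We next choose the length of a window. For an integer $c\ge0$, let $\Psi(c)$ be the average of
\[
H(X_{i,t+1}\mid X_{i,t},Y_{i,t+c},\om)
\]
over $0\le i\le J$ and $|t|\le2U$. This is a non-increasing function with values in $[0,n]$. By pigeonholing, there is an integer $\ell\in[N^{1/3},N^{1/2}]$ such that
\begin{equation}\label{window}
\Psi(q)-\Psi(6A\ell)=o(1),\qquad q:=\lfloor\lambda\ell/3\rfloor.
\end{equation}
Put
\[
L=\lfloor q/(4A)\rfloor,\qquad r=\lfloor\lambda L/(4A)\rfloor,\qquad \tau=2Ar.
\]
The numbers $q,L,r,\tau$ are comparable to $\ell$, while $\log N=o(p)$ and $p=o(\ell)$.

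Until the end of Section \ref{onewindow}, $(j,u)$ is a uniformly random pair of integers in $[\ell,J]\times[-U,U]$, independent of $(x,\om)$. All entropies are also conditioned on the random indices. By Lemma \ref{typical}, the pairs $(j-\ell,j)$ and $(j,j+L)$ are hyperbolic w.h.p.

Let $Z=Z(g_{j-\ell,\ell})$, which is determined by $\om^j$. Set
\begin{equation}\label{coordinates}
\begin{gathered}
X=X_{j,u},\qquad S=X_{j,u+q},\qquad Y=Y_{j,u+q},\\
\hat x=2^u(S-X),\qquad v=[\pi_Z\hat x]_q\in Z^\perp,\qquad b=P_Z\hat x\in Z.
\end{gathered}
\end{equation}
Inside the cube $X$, the coordinate $v$ records the position along the fiber. It is almost independent of the projection.

\begin{lemma}\label{product}
$I(v:Y\mid X,\om)=o(\ell)$.
\end{lemma}

\begin{proof}
Fix $j,u,\om$, and put $i=j-\ell$ and $g=g_{i,\ell}$. The mutual information is always $O(\ell)$, so we may assume that $(i,j)$ is hyperbolic. Put $a=u+\lfloor\log\sigma_m(g)\rfloor$ and
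\begin{gather*}
v_0=[\pi_ZG_jx]_u,\qquad v_1=[\pi_ZG_jx]_{u+q},\\
X_*=X_{i,a-3A\ell},\quad X^*=X_{i,a-2q},\quad Y_*=Y_{i,a-q},\quad Y^*=Y_{i,a+3A\ell}.
\end{gather*}
Each of the following holds up to $2^{O(p)}$ choices.
\begin{itemize}
\item $X$ and $(v_0,Y_{j,u})$ determine each other, because $\angle(K_j,Z)\ge2^{-p}$. Also, $(X,v_1)$ determines $v$.
\item $X$ determines $X_*$, and $Y^*$ determines $Y$, by (R1).
\item $Y_{j,u}$ determines $Y_*$, by \eqref{hyp}.
\item $X^*$ determines $v_1$, because $\|\pi_Zg\|\le2^{-3q}\sigma_m(g)$.
\end{itemize}
Since $v_0$ is a function of $v_1$ and $Y_{j,u}$ is a function of $Y$, the chain rule gives
\begin{align*}
I(v:Y\mid X)&\le I(X^*,v_1:Y^*,Y\mid X_*,v_0,Y_*,Y_{j,u})+O(p)\\
&\le I(X^*:Y^*\mid X_*,Y_*)+O(p)\\
&\le\sum_{t=a-3A\ell}^{a-2q-1}I(X_{i,t+1}:Y_{i,t+6A\ell}\mid X_{i,t},Y_{i,t+q})+O(p).
\end{align*}
The last line uses $t+q\le a-q\le a+3A\ell\le t+6A\ell$. Now average over $j,u,\om$. The shift $a-u$ is $O(\ell)$ and does not depend on $u$. So the sum has average $O(\ell)(\Psi(q)-\Psi(6A\ell))$, and \eqref{window} applies.
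\end{proof}

\section{Renormalization and entropy inequalities: One window}\label{onewindow}

This section shows that $\phi$ and $D$ rarely grow at the same place.

\begin{proposition}\label{dichotomy}
For every fixed $\eta_0>0$, the probability that both
\begin{equation}\label{both}
\phi(j,u+p)-\phi(j,u)\ge\eta_0p\quad\text{and}\quad D(j,u+\tau)-D(j,u)\ge\eta_0\tau
\end{equation}
hold is $o(1)$.
\end{proposition}

The next lemma turns almost invariance into an entropy bound.

\begin{lemma}\label{invariance}
Given $\e,\eta>0$, there are $M\ge1$ and $\e'>0$ with the following property. Let $\beta$ be a compactly supported probability measure on $\R^m$. Let $\zeta_0,\dots,\zeta_m$ have norm at most $1/\e$, each at distance at least $\e$ from the affine span of its predecessors. Suppose that the translates of $\beta*\varphi_1$ by these vectors are within $\e'$ of each other in $L^1$. Then
\[
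h(\beta*\varphi_{4^AM})-h(\beta*\varphi_M)\le\eta.
\]
\end{lemma}

\begin{proof}
Put $f=\beta*\varphi_M$ and $f_z=f(\cdot-z)$. Let $B\ge1$ and $|z|\le BM$. Up to an error $O_\e(1)$, the vector $z$ is a sum of $O_\e(BM)$ vectors $\pm(\zeta_l-\zeta_0)$. Therefore
\begin{equation}\label{TV}
\|f_z-f\|_1\lesssim_\e BM\e'+M^{-1}.
\end{equation}
For every $z$, convexity reduces the bounds
\[
\KL(f_z\|f)\le|z|^2/M^2,\qquad \int(f_z/f)^3f\le e^{3|z|^2/M^2}
\]
to the Gaussian case, where they are explicit. For $|z|\le BM$, Cauchy--Schwarz gives
\[
\KL(f_z\|f)\le2\int(f_z/f-1)^2f\lesssim_B\|f_z-f\|_1^{1/2}.
\]
Let $z$ be Gaussian with covariance $(16^A-1)M^2I$. The entropy difference in the lemma equals $\E\KL(f_z\|\E f_z)$, which is at most $\E\KL(f_z\|f)$. Choose $B$ so that $|z|>BM$ contributes at most $\eta/2$. Then choose $M$ large and $\e'$ small, and use \eqref{TV}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
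\emph{Step 1: a second point on the fiber.}
Let $x'$ be a conditionally independent copy of $x$ given $(X,Y,\om)$. Define $S',\hat x',v',b'$ from $x'$ as in \eqref{coordinates}. Put
\[
R=(X,v,v'),\qquad w=v'-v,\qquad \cA=\{|w|\ge2^{-3p}\}.
\]
The event $\cA$ is determined by $R$. Since $x$ and $x'$ have the same value of $Y$,
\begin{equation}\label{fiber}
\dist(w+b'-b,K_j)\lesssim2^{-q}.
\end{equation}

We claim that, outside an event of probability $o(1)$, the first inequality in \eqref{both} implies $\cA$. By (E2), it gives $\imath(X_{j,u+p}\mid X,Y,\om)\ge\eta_0p-\log N$. By (E3), we then have $|\hat x'-\hat x|\ge2^{-p}$. Finally, $\angle(K_j,Z)\ge2^{-p}$ and \eqref{fiber} give $|\hat x'-\hat x|\lesssim2^p(|w|+2^{-q})$. This proves the claim.

Next we show that $R$ reveals little about the future of $\om$. For fixed $j$, the sum of $I(S:\om\mid X,\om^j)$ over $u$ is at most $qI(x:\om)\le q\kappa$. Its average over $u$ is thus $o(\ell)$. By conditional independence,
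\[
I(v':S,\om\mid X,\om^j)\le I(v:Y,\om\mid X,\om^j)\le I(S:\om\mid X,\om^j)+I(v:Y\mid X,\om).
\]
Lemma \ref{product}, the chain rule and the symmetry between $x$ and $x'$ now give
\begin{equation}\label{information}
I(\om:S,R\mid X,\om^j)+I(\om:S',R\mid X,\om^j)=o(\ell).
\end{equation}

\emph{Step 2: almost invariance.}
On $\cA$, define for $j\le i\le j+L$
\[
F_i=G_iG_j^{-1},\qquad Z_i=F_iZ,\qquad \rho_i=\dist(F_iw,Z_i),\qquad T_i=\rho_i^{-1}F_i|_Z.
\]
Write $\rho_i^{-1}F_iw=e_i+c_i$, where $c_i\in Z_i$ and $e_i$ is a unit vector orthogonal to $Z_i$. These objects are determined by $(\om^i,R)$. By (R1), we have $\rho_i\ge2^{-AL-3p}$ and
\begin{equation}\label{Tstep}
|T_{i+1}z|\le4^A|T_iz|,\qquad z\in Z.
\end{equation}
Applying $\rho_i^{-1}F_i$ to \eqref{fiber} gives
\begin{equation}\label{fiberi}
\dist\big(e_i+(T_ib'+c_i)-T_ib,\ K_i\big)\lesssim2^{2AL+3p-q}=o(1).
\end{equation}
Let $\beta_i$ and $\beta_i'$ be the laws of $T_ib$ and $T_ib'+c_i$ given $(\om^i,R)$. They are measures on $Z_i$. For a constant $M$, put
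\[
\Delta_i=h(\beta_i*\varphi_{4^AM})-h(\beta_i*\varphi_M)\in[0,2Am].
\]
We will show that for every small $\eta>0$ there is $M$ with
\begin{equation}\label{Delta}
\sum_{i=j+1}^{j+L}\E[1_{\cA}\Delta_i]\le O(\eta L)+o(\ell).
\end{equation}

Let $i-j$ be uniform in $\{1,\dots,L\}$, and let $k\to\infty$ slowly. By \eqref{information} and the chain rule,
\begin{equation}\label{next}
I(S:\om^{i+k}\mid\om^i,R)+I(S':\om^{i+k}\mid\om^i,R)\le k\,o(\ell)/L=o(1).
\end{equation}
Moreover, $X$ is a function of $(x,\om^i)$. So the left side of \eqref{localKL} is at most
\[
O(k\kappa/J)+I(R:\om^{i+k}\mid X,\om^i)=o(1).
\]
Thus Lemma \ref{typical} applies, with the indices included in $R$. Let $\e$ be given by that lemma, and let $M,\e'$ be given by Lemma \ref{invariance}.

Suppose that $\cA$ holds and $\angle(K_{i,k},Z_i)>\e$. There is a unique $\zeta\in Z_i$ with $e_i+\zeta\in K_{i,k}$. It satisfies $|\zeta|\le1/\e$ and is determined by $(\om^{i+k},R)$. We have $d(K_i,K_{i,k})=o(1)$ w.h.p., and then \eqref{fiberi} gives
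\begin{equation}\label{shift}
T_ib'+c_i=T_ib+\zeta+o(1).
\end{equation}
By \eqref{next} and Pinsker's inequality, the laws of $T_ib$ and $T_ib'+c_i$ given $(\om^{i+k},R)$ are w.h.p.\ within $o(1)$ of $\beta_i$ and $\beta_i'$ in total variation. Convolution with $\varphi_1$ absorbs the error in \eqref{shift}. Hence, outside an event of probability $o(1)$, whenever $\zeta$ is defined it satisfies
\begin{equation}\label{good}
\|(\beta_i*\varphi_1)(\cdot-\zeta)-\beta_i'*\varphi_1\|_1\le\e'/2.
\end{equation}

Discard a set of values of $(\om^i,R)$ of probability $O(\eta)+o(1)$. For the remaining values in $\cA$, the bound \eqref{Qnonconc} holds, and with conditional probability at least $1/2$ the vector $\zeta$ is defined and satisfies \eqref{good}. If $\zeta$ is within $\e$ of an affine hyperplane $\Gamma\subset Z_i$, then
\[
\angle\big(K_{i,k},\operatorname{span}(e_i+\Gamma)\big)\le\e.
\]
This span has dimension $m$, so the event has conditional probability at most $2\eta<1/2$. We can therefore choose $\zeta_0,\dots,\zeta_m$ one after another, all satisfying \eqref{good}, as in Lemma \ref{invariance}. So $\Delta_i\le\eta$, and \eqref{Delta} follows.

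\emph{Step 3: $b$ has almost maximal entropy.}
Write $H_W$ and $h_W$ for the entropies of conditional laws given $W$, regarded as functions of $W$. With $\xi$ a standard Gaussian in $Z_i$, put
\[
\mathsf h_i=\E\big[1_{\cA}\,h_{\om^i,R}(b+MT_i^{-1}\xi)\big].
\]
Since $T_j^{-1}=|w|I$, we have $\mathsf h_j\ge-O(p)$. To pass from $i$ to $i+1$, first reveal $\om_{i+1}$, and then change the covariance of the noise using \eqref{Tstep}. This gives
\[
\mathsf h_i-\mathsf h_{i+1}\le I(S:\om_{i+1}\mid\om^i,R)+\E[1_{\cA}\Delta_{i+1}].
\]
By \eqref{information} and \eqref{Delta},
\begin{equation}\label{hend}
\mathsf h_{j+L}\ge-O(\eta L)-o(\ell).
\end{equation}

Suppose that $(j-\ell,j)$ and $(j,j+L)$ are hyperbolic, and write $F=F_{j+L}$. The affine space $w+Z$ meets $K_j$ at a point of norm $O(2^p)$. So \eqref{hyp} gives $\rho_{j+L}\lesssim2^{2p}\sigma_{m+1}(F)$. It also gives $|Fz|\ge2^{-2p}\sigma_m(F)|z|$ for $z\in Z$. Therefore
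\[
M\|T_{j+L}^{-1}\|\lesssim M2^{4p-\lambda L}=o(2^{-\tau}).
\]
Whenever $M\|T_{j+L}^{-1}\|\le2^{-\tau}$, the entropy in the definition of $\mathsf h_{j+L}$ is at most $H_{\om^{j+L},R}([b]_\tau)-m\tau+O(1)$. On the rest of $\cA$, which has probability $o(1)$, it is $O(\ell)$. By \eqref{information}, conditioning on all of $\om$ costs a further $o(\ell)$. As $\eta$ is arbitrary, \eqref{hend} yields
\begin{equation}\label{full}
\E\big[1_{\cA}\big(m\tau-H_{\om,R}([b]_\tau)\big)\big]\le o(\ell).
\end{equation}

\emph{Step 4: conclusion.}
Let $\mathcal B$ be the second event in \eqref{both}. It says that $\imath(Y_{j,u+\tau}\mid Y_{j,u},\om)\le(m-\eta_0)\tau$. Fix $(\om,R)$ with $\angle(K_j,Z)\ge2^{-p}$. Then $Y_{j,u}$ has $O(1)$ possible values, so $Y_{j,u+\tau}$ has $O(2^{(m-\eta_0)\tau})$ possible values on $\mathcal B$. Since $v$ is known and $\tau\le q$, each of them determines $[b]_\tau$ up to $2^{O(p)}$ choices. Hence
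\[
H_{\om,R}([b]_\tau)\le m\tau-\eta_0\tau\,\Q(\mathcal B\mid\om,R)+O(p).
\]
By \eqref{full}, $\Q(\cA\cap\mathcal B)=o(1)$. The claim in Step 1 finishes the proof.
\end{proof}

\section{Output of the renormalization}\label{output}

We now prove Proposition \ref{key}. In this section $j$ and $u$ are deterministic, with $0\le j\le J$ and $|u|\le2U$. Write $(j,u)\preceq(j',u')$ if $u'-u\ge A|j'-j|$, and put $\bar D=D(0,N)-D$.

\begin{lemma}\label{monotone}
With high probability, the following hold for all indices at once, up to errors $O(\log N)$.
\begin{enumerate}
\item[(a)] $\phi$ is non-decreasing and $\bar D$ is non-increasing for $\preceq$. Both are $n$-Lipschitz in $u$.
\item[(b)] $\phi(j,u)\ge0$, with equality if $2^{-u}\ge\|G_j|_K\|$.
\item[(c)] $\bar D(j,u)\ge0$, with equality if the cells of $Y_{j,u}$ have diameter $O(2^{-N})$.
\item[(d)] $\phi(0,N)\ge\mathsf a(N)-\mathsf b(N)$.
\end{enumerate}
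\end{lemma}

\begin{proof}
We use (E1) and (E3) with $T=10\log N$, and a union bound. Let $(j,u)\preceq(j',u')$. By (R1), $X_{j',u'}$ determines $X_{j,u}$ up to $O(1)$ choices, and a cell of $Y_{j,u}$ meets $O(\mathrm{vol}_{j,u}/\mathrm{vol}_{j',u'})$ cells of $Y_{j',u'}$. This gives monotonicity. The Lipschitz bounds come from the nesting of dyadic cubes. In (b), $X_{j,u}$ has $O(1)$ possible values given $(y,\om)$.

Let $f$ be the density of $y$ given $\om$. We have $\E[2^{D(j,u)}/f(y)]\le1$, so
\begin{equation}\label{density}
D(j,u)\le\log f(y)+O(\log N).
\end{equation}
Given $[x]_N$ and $\om$, the point $y$ has density $O(2^{mN})$ and lies in a ball of radius $O(2^{-N})$. By (E3), $\log f(y)\le D(0,N)+O(\log N)$. This proves the inequality in (c). The case of equality follows by counting the cells of $Y_{j,u}$ that meet a cell of $Y_{0,N}$. Finally, Bayes' formula gives $2^{-\phi(0,N)}\lesssim2^{mN-\mathsf a(N)}/f(y)$. Since $D(0,N)=mN-\mathsf b(N)$, (d) follows from \eqref{density}.
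\end{proof}

Work on the event in Lemma \ref{monotone}. For a large constant $C$, replace $\phi$ and $\bar D$ by
\[
\Big(\max_{(j',u')\preceq(j,u)}\phi(j',u')-C\log N\Big)_+,\qquad\Big(\min_{(j',u')\preceq(j,u)}\bar D(j',u')-C\log N\Big)_+.
\]
This changes them by $O(\log N)$, and makes monotonicity, (b) and (c) exact. In particular, $\phi=0$ for $u\le-AJ$ and $\bar D=0$ for $u\ge2AJ$. So no boundary terms appear below. Define
\begin{align*}
\cJ(j)&=\sum_{|u|\le U}\frac{\phi(j,u+p)-\phi(j,u)}p\,\bar D(j,u)\\
&=\sum_{|u|\le U}\phi(j,u)\,\frac{\bar D(j,u-p)-\bar D(j,u)}p.
\end{align*}
The two expressions show that the sum can only increase when $\phi$ or $\bar D$ is replaced by a larger monotone function. For $j\le j'\le j+r$, we have
\[
\phi(j',u+Ar)\ge\phi(j,u),\qquad \bar D(j',u+Ar)\ge\bar D(j,u+\tau).
\]
It follows that
\begin{equation}\label{step}
\cJ(j)-\cJ(j')\le\mathcal R(j):=\sum_{|u|\le U}\frac{\phi(j,u+p)-\phi(j,u)}p\big(\bar D(j,u)-\bar D(j,u+\tau)\big).
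\end{equation}
Each term of $\mathcal R(j)$ is non-negative and $O(r)$. It is $O(\eta_0r)$ unless \eqref{both} holds. Since $\ell=o(N)$, Proposition \ref{dichotomy} gives
\begin{equation}\label{errors}
\sum_{j\le J}\mathcal R(j)=o(N^2r)\quad\text{w.h.p.}
\end{equation}

By (R2), \eqref{transfer} and Lemma \ref{typical}, there is $j_*\in[J/2,J]$ such that $(0,j_*)$ is hyperbolic w.h.p. We claim that $\cJ(j_*)=0$ in this case. If $\phi(j_*,u+p)>0$, then $2^{-u-p}<\|G_{j_*}|_K\|$. By \eqref{hyp}, the cells of $Y_{j_*,u}$ then have diameter $O(2^{3p-\lambda j_*})=O(2^{-N})$. So $\bar D(j_*,u)=0$, which proves the claim.

Apply \eqref{step} along the sequence formed by $0$, the indices in one residue class modulo $r$, and $j_*$. Averaging over the residue class and using \eqref{errors}, we obtain
\[
\cJ(0)\le\mathcal R(0)+\frac1r\sum_{j\le J}\mathcal R(j)=o(N^2)\quad\text{w.h.p.}
\]
By monotonicity, $\cJ(0)\ge\phi(0,N-t)\,\bar D(0,N-t)$. So one of the two factors is $o(N)$. On the other hand, Lemma \ref{monotone} and \eqref{phiD} give
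\begin{align*}
\phi(0,N-t)&\ge\mathsf a(N)-\mathsf b(N)-nt-O(\log N),\\
\bar D(0,N-t)&=mt+\mathsf b(N-t)-\mathsf b(N)+O(\log N).
\end{align*}
This proves Proposition \ref{key}, and with it Theorems \ref{discrete} and \ref{main}.

\section{Curves and random matrix products}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $\theta$ have law $\nu$, and let $\om_0$ be independent and uniform in $[0,1)$. For $j\ge1$, let $\om_j=I_j$ be the interval of the grid $\om_0+2^{-j}\mathbb Z$ that contains $\theta$. Given $\om^j$, the law of $\theta$ is the normalized restriction of $\nu$ to $I_j$. Let $\theta_j$ be the left endpoint of $I_j\cap[-1,1]$. Put $G_0=I$ and
\[
G_jx=\big(2^{-ij}\gamma^{(i)}(\theta_j)\cdot x\big)_{i=1}^n,\qquad j\ge1.
\]
For $z\in\R^n$, let $f_z(t)=\sum_{l=1}^nz_lt^{l-1}/(l-1)!$. Note that $2^{-nj}|x|\lesssim|G_jx|$. With $t=2^j(\theta-\theta_j)\in[0,1]$, Taylor's formula gives, uniformly as $j\to\infty$,
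\begin{equation}\label{taylor}
2^{-ij}\gamma^{(i)}(\theta)\cdot x=f_{G_jx}^{(i-1)}(t)+o(|G_jx|),\qquad1\le i\le n.
\end{equation}
So $|G_jx|$ is comparable to $\max_i2^{-ij}|\gamma^{(i)}(\theta)\cdot x|$. Hence $\sigma_i(G_{j+k}G_j^{-1})$ is comparable to $2^{-ik}$, which gives (R1) and (R2). It also follows that $K=\ker\Pi_\theta^{(m)}$.

To check (R3), let $W_Z$ be the Wronskian of the polynomials $f_z$, where $z$ runs over an orthonormal basis of $Z\in Gr(m,\R^n)$. It is a nonzero polynomial of degree at most $n^2$. By compactness, its norm is bounded below uniformly in $Z$. For $j$ large in terms of $\e$, \eqref{taylor} shows that $\angle(G_jK,Z)\le\e$ implies $|W_Z(t)|\lesssim\e$. This confines $\theta$ to $O(1)$ subintervals of $I_j$ of length $O(\e^{1/n^2}2^{-j})$. Iterating \eqref{perfect}, we find $\alpha>0$ with
\[
\PP\big(\angle(G_jK,Z)\le\e\mid\om^j\big)\lesssim\e^\alpha\,\frac{\nu(3I_j)}{\nu(I_j)}.
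\]

It remains to bound this ratio for most $j$. Fix $\eta>0$. The binary digits of $\theta-\om_0$ modulo $1$ are independent and uniform. We have $3I_j\subset I_{j-k}$ unless the digits in places $j-k+1,\dots,j$ are all equal. Fix a large $k$ and apply Hoeffding's inequality in each residue class modulo $k$. Outside an event of exponentially small probability, there are at most $\eta J/3$ such exceptions with $j\le J$. Also, $\nu(I_J)\ge4^{-J}$ outside an event of probability $O(2^{-J})$, and then
\[
\sum_{k<j\le J}\log\frac{\nu(I_{j-k})}{\nu(I_j)}\le2kJ.
\]
So $\nu(3I_j)\le2^{6k/\eta}\nu(I_j)$ for all but $2\eta J/3+O(k)$ indices $j\le J$. Taking $\e$ small gives (R3), and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walks}]
We have already seen that \eqref{schubert} is necessary, so assume it holds. Take $\om_j=g_j$ and $G_j=g_j\cdots g_1$. Then (R1) holds, and Oseledets' theorem gives $K(G_j)\to K$ almost surely, with $K$ as in \eqref{oseledets}. The space $G_jK$ is independent of $\om^j$ and has the same law as $K$. By \eqref{schubert} and compactness,
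\begin{equation}\label{uniform}
\lim_{\e\to0}\sup_Z\PP(\angle(K,Z)\le\e)=0.
\end{equation}
This gives (R3).

For (R2), put $\Sigma_d=\chi_1+\dots+\chi_d$ and note that
\[
\log\gap(G_k)=2\log\|\wedge^mG_k\|-\log\|\wedge^{m-1}G_k\|-\log\|\wedge^{m+1}G_k\|.
\]
Fix $\eta>0$. Split the product into blocks of a large fixed length. Submultiplicativity and Hoeffding's inequality give $\log\|\wedge^dG_k\|\le k(\Sigma_d+\eta)$, outside an event of exponentially small probability. For a lower bound, let $\mathbf z$ be a unit $m$-vector spanning $Z$. Then
\[
|(\wedge^mG_k)\mathbf z|\ge\max\big\{2^{-Amk},\ \|\wedge^mG_k\|\,\angle(K(G_k),Z)^m\big\}.
\]
By \eqref{uniform}, there is $k_0$ such that $\log|(\wedge^mG_{k_0})\mathbf z|$ has mean at least $k_0(\Sigma_m-\eta)$ for every $Z$. Azuma's inequality, applied to blocks of length $k_0$, gives $\log\|\wedge^mG_k\|\ge k(\Sigma_m-2\eta)$ outside an event of exponentially small probability. Since $2\Sigma_m-\Sigma_{m-1}-\Sigma_{m+1}=\chi_m-\chi_{m+1}>0$, we obtain (R2). Theorem \ref{main} applies.
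\end{proof}

\begin{proof}[Proof of Corollary \ref{affine}]
Let $\mu$ be the self-affine measure, and let $H$ be the entropy of its weights. Choose the $g_j$ among the $A_i$ with these weights. By the theorems of Furstenberg and of Guivarc'h and Raugi (see \cite[Part A, Chapters III and IV]{BL85}), the hypothesis implies that $0>\chi_1>\dots>\chi_n$ and that \eqref{schubert} holds for each $m$. Let $K^{(m)}$ be the space \eqref{oseledets}, with $K^{(n)}=\{0\}$.

We use Feng's Ledrappier--Young formula \cite{Fen23}. It provides $d_1,\dots,d_n\in[0,1]$ such that, almost surely, $\pi_{K^{(m)}}\mu$ is exact dimensional of dimension $d_1+\dots+d_m$ for each $m\le n$. Under strong separation, it also gives $H=\sum_id_i|\chi_i|$.

For every $s<\dim\mu$, some restriction of $\mu$ is a Frostman measure of exponent $s$. So \eqref{measures} gives $d_1+\dots+d_m=\min\{m,\dim\mu\}$ for all $m$. Therefore
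\[
H=\sum_{i=1}^n\min\{1,(\dim\mu-i+1)_+\}\,|\chi_i|,
\]
which is the equation defining the Lyapunov dimension.
\end{proof}

\end{document}
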